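\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddt}{\frac{\mathrm{d}}{\mathrm{d}t}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks

\begin{document}
\title{Stable formation of discontinuities for the generalized surface
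quasi-geostrophic equation on the half-plane\\ in the whole supercritical range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle\vspace{-1.2cm}

\begin{abstract}
We study the generalized surface quasi-geostrophic (SQG) equation with kernel
$K(x)=x^\perp/|x|^{2+2\alpha}$, $0<\alpha<\frac12$, on a half-plane with an impermeable
and insulating wall. There is no force. The dissipation is either absent or given by
$(-\Delta_N)^{\gamma/2}$ with any supercritical order $\gamma<2\alpha$. We prove that
solutions with smooth initial data can form a jump discontinuity in finite time. The
singularity is stable: no symmetry is assumed, and it persists under small $L^\infty$
perturbations of the data and small changes of $\alpha$ and $\gamma$. The range of
$\gamma$ is sharp. More generally, for a subordinate diffusion with jump kernel $J$,
continuity breaks down if $\int_{|z|<1}|z|^{2\alpha}J(z)\dd z<\infty$, and global
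continuous solutions exist otherwise. The proof shows that the Bahouri--Chemin cross
attracts nearby solutions at smaller and smaller scales. It rests on a one-sided estimate
for a singular quadratic form and on a Liouville theorem for the linearized motion of the
front.
\end{abstract}

\section{Introduction and Main Results}

Let $D=\{x\in\R^2:x_2>0\}$ and $0<\alpha<\frac12$. We consider the problem
\begin{equation}\label{SQG}\tag{SQG}
\left\{\begin{aligned}
&\omega_t+u\cdot\nabla\omega+\cL\omega=0,\qquad (t,x)\in\R^+\times D,\\
&u(t,x)=\int_D\big(K(x-z)-K(x-\bar z)\big)\omega(t,z)\dd z,\\
&\omega(0,x)=\omega_0(x),
\end{aligned}\right.
\end{equation}
where $K(x)=x^\perp/|x|^{2+2\alpha}$, $x^\perp=(x_2,-x_1)$ and $\bar z=(z_1,-z_2)$. Up to a
constant factor, $u=\nabla^\perp(-\Delta)^{-1+\alpha}\omega$ with the Dirichlet Laplacian,
so no fluid crosses the wall. The dissipation is a function of the Neumann Laplacian, so
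the scalar does not diffuse through the wall either:
\[
\cL=P(-\Delta_N),\qquad P(\lambda)=\int_0^\infty(1-e^{-s\lambda})\,\mu(\mathrm ds),
\]
where $\mu\ge0$ is a measure with $\int\min(s,1)\,\mu(\mathrm ds)<\infty$. The main
examples are $\cL=0$ and $\cL=(-\Delta_N)^{\gamma/2}$, $0<\gamma<2$. We always extend
$\omega$ evenly in $x_2$. Then \eqref{SQG} holds on $\R^2$ with
$u=K*(\sgn(x_2)\,\omega)$ and
\[
\cL f(x)=\mathrm{p.v.}\int_{\R^2}\big(f(x)-f(x+z)\big)J(z)\dd z,\qquad
J(z)=\int_0^\infty\frac{e^{-|z|^2/4s}}{4\pi s}\,\mu(\mathrm ds).
\]

For $\cL=0$, the family \eqref{SQG} joins the two-dimensional Euler equations
($\alpha=0$) to the SQG equation ($\alpha=\frac12$) studied in \cite{CMT}. Kiselev, Ryzhik,
Yao and Zlato\v s \cite{KRYZ} used the hyperbolic flow of Kiselev and \v Sver\'ak \cite{KS}
to produce singular patches on $D$ for $\alpha<\frac1{24}$; see \cite{GP,MTXX} for
extensions. Zlato\v s \cite{Z} proved local well-posedness and blow-up from smooth data on
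$D$ for $\alpha\le\frac14$; see also \cite{JKY}. These singular solutions are odd in $x_1$,
and the barrier argument of \cite{Z} stops working at $\alpha\approx0.257$. On the whole
plane, Yu, Zheng and Jiu \cite{YZJ} showed that an interval of existence survives a small
change of $\alpha$, and they compared this with the singularity of \cite{KRYZ}. It is
natural to ask whether the singularity also survives small changes, both of $\alpha$ and of
the data.

For $\cL=(-\Delta)^{\gamma/2}$, the maximum principle makes $\gamma=2\alpha$ the critical
order. Without a boundary, solutions of the critical equation are globally regular; see
\cite{CV,KNV} for $\alpha=\frac12$ and \cite{CIW} for $\alpha<\frac12$. Whether a
supercritical dissipation allows singularities is a central question in the subject.
Dabkowski, Kiselev, Silvestre and Vicol \cite{DKSV} found an integral condition on the
dissipation which gives regularity for the SQG and Burgers equations, and they showed that
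it is sharp for the Burgers equation. Silvestre, Vicol and Zlato\v s \cite{SVZ} showed that
a prescribed divergence-free supercritical drift can destroy continuity. There has been
recent progress on related problems, including blow-up for forced generalized SQG equations
\cite{CDLM}, for an infinite energy reduction \cite{HQSW} and for the unforced porous media
equation \cite{Zh}. We are not aware of a published singularity result for \eqref{SQG} with
$0<\alpha<\frac12$ and nonzero dissipation, or of one that does without symmetry.

In this paper we answer both questions on the half-plane, for every $0<\alpha<\frac12$.
The condition on the dissipation is
\begin{equation}\label{Dini}
\int_{|z|<1}|z|^{2\alpha}J(z)\dd z<\infty .
\end{equation}
It is equivalent to $\int_1^\infty P(\lambda^2)\lambda^{-1-2\alpha}\dd\lambda<\infty$,
since both conditions amount to $\int_0^1s^\alpha\mu(\mathrm ds)<\infty$. For
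$(-\Delta_N)^{\gamma/2}$ it says that $\gamma<2\alpha$.

Let us describe the proof. The function $S(x)=\sgn x_1$, whose odd extension is the cross of
Bahouri and Chemin \cite{BC}, is an inviscid steady state. For a solution with
$|\omega|\le1$ and a point $X(t)e_1$ on the wall, we consider the difference
\[
\delta(t,x)=S(x)-\omega\big(t,x+X(t)e_1\big).
\]
Then $x_1\delta\ge0$, and local integrals of $x_1\delta$ measure the distance from $S$. We
show that if this distance is small at scale $r$, then after a time of order $r^{2\alpha}$
it is equally small at scale $\kappa r$, for a fixed $\kappa<1$. The waiting times are
summable, and \eqref{Dini} says that the errors caused by $\cL$ are summable too.

There are two difficulties. First, $\delta$ is of order one near the origin, and we have no
control of its derivatives there. Proposition \ref{calib} shows that its self-interaction is
nevertheless dominated by the compression due to $S$. Second, without symmetry the front
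between the two signs can drift, tilt and carry waves. These motions are handled by a
Liouville theorem, Proposition \ref{liou}.

The argument uses only the equation and a comparison principle, so we work with the
following notions of solution.

\begin{definition}\label{def}
A \emph{weak solution} on $[0,T]$ is a weakly continuous function
$\omega\in L^\infty(0,T;L^1\cap L^\infty)$, even in $x_2$, which solves \eqref{SQG} in
distributions on $(0,T)\times\R^2$. It is \emph{classical} if it belongs to
$C([0,T];L^1\cap C_0)$ and is locally Lipschitz in $(0,T)\times D$.

A \emph{barrier} on $[t_0,t_1]$ is a Lipschitz function $\Phi(t,x)$, even in $x_2$ and
independent of $x$ for large $|x|$, such that $\nabla_x^2\Phi\in L^\infty$ and
$\Phi_t+u\cdot\nabla\Phi+\cL\Phi\ge0$ a.e. A weak solution is \emph{admissible} if, for
$t_0=0$ and for almost every $t_0>0$, and for each choice of sign,
\[
\pm\omega(t_0)\le\Phi(t_0)\quad\Longrightarrow\quad\pm\omega(t_1)\le\Phi(t_1)
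\]
for every $t_1>t_0$ and every barrier on $[t_0,t_1]$.
\end{definition}

Constants are barriers, so admissible solutions satisfy
$\|\omega(t)\|_{L^\infty}\le\|\omega_0\|_{L^\infty}$. Our main result is the following.

\begin{theorem}\label{th1}
Let $\cA\subset(0,\frac12)$ be a compact interval. There exist $\eps_*\in(0,\frac12)$ and
$T>0$, depending only on $\cA$, with the following property. Let $\alpha\in\cA$,
$A,\rho>0$ and $\omega_0\in L^1\cap L^\infty(D)$. Suppose that
\begin{equation}\label{data}
\|\omega_0\|_{L^\infty}\le A,\qquad
\sgn(x_1)\,\omega_0(x)\ge(1-\eps_*)A\quad\text{for }|x_1|\ge\eps_*\rho,\ |x|\le\rho/\eps_*,
\end{equation}
and
\begin{equation}\label{small}
\int_{\R^2}\min(|z|,\rho)^{2\alpha}J(z)\dd z\le\eps_*A .
\end{equation}
Put $T_1=T\rho^{2\alpha}/A$, and let $t\in[T_1,2T_1]$. Then for every admissible solution of
\eqref{SQG} on $[0,t]$ there is $X\in\R$ such that, for both signs,
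\begin{equation}\label{jump}
\pm\,\omega(t,x)\ge\frac A2\quad\text{for a.e. $x$ with }\
0<2x_2\le\pm(x_1-X),\ \ |x-Xe_1|\le\frac\rho8 .
\end{equation}
In particular, $\omega(t)$ is discontinuous at the boundary point $Xe_1$.
\end{theorem}

Under \eqref{Dini}, condition \eqref{small} holds for any given $A$ once $\rho$ is small.
The next theorem provides the solutions. It also shows that the discontinuity is not an
instantaneous effect of the boundary.

\begin{theorem}\label{th2}
Let $0<\alpha<\frac12$.
\begin{enumerate}[\rm(i)]
\item Let $\omega_0=e^{s\Delta}f$, where $s>0$ and $f$ is bounded, compactly supported and
even in $x_2$. Then \eqref{SQG} has a classical solution on some interval $[0,T_0]$, and
$\partial_1^i(x_2\partial_2)^j\omega$ is bounded and continuous on $[0,T_0]\times\overline D$
for all $i,j\ge0$.
\item If \eqref{Dini} holds, then every classical solution is admissible.
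\item If $P$ is unbounded, then every $\omega_0\in L^1\cap L^\infty$ has a global admissible
solution. If \eqref{Dini} also holds, then every classical solution extends to a global
admissible solution.
\end{enumerate}
\end{theorem}

Condition \eqref{Dini} cannot be weakened.

\begin{theorem}\label{th3}
Let $0<\alpha<\frac12$ and suppose that \eqref{Dini} fails. Then every Lipschitz
$\omega_0\in L^1(D)$ has a global admissible solution with a modulus of continuity on
$\overline D$ that is independent of time.
\end{theorem}

For the fractional Laplacian these results give the following dichotomy.

\begin{corollary}\label{cor}
Let $0<\alpha<\frac12$ and $\cL=(-\Delta_N)^{\gamma/2}$ with $0\le\gamma<2$, where $\gamma=0$
stands for $\cL=0$.
\begin{enumerate}[\rm(i)]
\item If $\gamma<2\alpha$, there are a real analytic Schwartz function $\omega_0$ and
$T_2<\infty$ such that a classical solution exists for a short time, but none exists on
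$[0,T_2]$. Every admissible solution on $[0,T_2]$ has a jump discontinuity throughout an
interval of times. The last two assertions remain true for all integrable data in an
$L^\infty$ neighborhood of $\omega_0$ and for all exponents close to $(\alpha,\gamma)$.
\item If $\gamma\ge2\alpha$, every Lipschitz $\omega_0\in L^1(D)$ has a global admissible
solution which is H\"older continuous on $\overline D$, uniformly in time.
\end{enumerate}
\end{corollary}

\begin{remark}
Theorem \ref{th1} gives new information also for $\cL=0$. For $\alpha\le\frac14$ the unique
local solutions of \cite{Z} are classical in our sense. Hence they blow up for a nonempty
$L^\infty$-open set of data in $C_c^\infty(\overline D)$.
\end{remark}

\begin{remark}
We do not treat $\alpha=\frac12$, where bounded scalars can have unbounded velocities. We
also do not treat the whole plane or Dirichlet dissipation, because the proof needs
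$|\omega|$ to stay close to $A$ up to the wall. We do not claim that admissible solutions
are unique, or that \eqref{jump} is the first singularity to appear.
\end{remark}

\begin{remark}
Several ideas come from elsewhere. The geometry is that of \cite{KS,KRYZ,SVZ}. Improving an
excess by compactness goes back to De Giorgi's work on minimal surfaces, and errors weighted
by the distance to an interface are used in \cite{FH}. Proposition \ref{calib} is related to
the minimality of half-spaces for nonlocal perimeters \cite{CRS}. The shift of Mellin lines
in Section \ref{Mellin} is Kondrat'ev's method \cite{Ko}. Theorem \ref{th2}{\rm(i)} follows
the abstract Cauchy--Kovalevskaya scheme \cite{Ni}. Theorem \ref{th3} is essentially a linear
statement, included to show sharpness. We prove it by the method of \cite{KNV,DKSV}; for
powers $2\alpha\le\gamma<1$ the H\"older estimate is due to Silvestre \cite{S}.
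\end{remark}

The paper is organized in the following way. Section \ref{pre} contains the basic facts on
the cross, the excess and the barriers. In Section \ref{QF} we estimate the self-interaction
of $\delta$. In Section \ref{Mellin} we prove the Liouville theorem. The theorems and the
corollary are proved in Section \ref{proofs}, except for Theorem \ref{th2}(ii), which is
proved in Appendix \ref{app}.

\section{Preliminaries}\label{pre}

From now on $\beta=2\alpha$. Until the end of the proof of Theorem \ref{th1}, constants
depend only on $\cA$ unless otherwise indicated. We write $B_R=\{x\in D:|x|<R\}$, and we set
$G(x)=|x|^{-\beta}/\beta$ for $x$ in $\R^2$ or in $\R$. Thus $K=(-\partial_2G,\partial_1G)$.
We fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on
$[2,\infty)$. The strength of the dissipation at unit scale is
\begin{equation}\label{nu}
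\nu=\int_{\R^2}\min(|z|,1)J(z)\dd z,\qquad\text{so that}\quad
\|\cL f\|_{L^p}\le2\nu\|f\|_{W^{1,p}},\quad p=1,\infty .
\end{equation}

Let $\cK(x,z)=K(x-z)-K(x-\bar z)$. Then $\cK(0,z)=-2z_2|z|^{-2-\beta}e_1$ and
\begin{equation}\label{far}
|\cK(x,z)-\cK(0,z)|\le C|x||z|^{-2-\beta}\qquad\text{for }|z|\ge2|x| .
\end{equation}
For $f\in L^\infty(D)$ we may therefore define
\[
V[f](x)=\int_D\big(\cK(x,z)-Z(z)e_1\big)f(z)\dd z,\qquad
Z(z)=-\frac{2z_2\,(1-\chi(|z|))}{|z|^{2+\beta}} .
\]
This field is continuous, divergence-free and tangent to the wall, and
\begin{equation}\label{Vbd}
|V[f](x)|\le C\|f\|_{L^\infty}(1+|x|)^{1-\beta}.
\end{equation}
The velocity of the cross is $U=V[S]$. To compute it, truncate the integral to
$[-R,R]\times[0,R]$, where the term with $Z$ vanishes by symmetry, integrate the derivative
of $G$, and let $R\to\infty$. This gives
\begin{equation}\label{U}
U(x)=\Big(-4\int_0^{x_1}G(s,x_2)\dd s,\ \ 4\int_0^{x_2}G(x_1,s)\dd s\Big).
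\end{equation}
In particular,
\begin{equation}\label{Ubd}
\frac4\beta\,\frac{|x_1|}{|x|^{\beta}}\le-\sgn(x_1)\,U_1\le C\frac{|x_1|}{|x|^{\beta}},\qquad
U_2\ge\frac4\beta\,\frac{x_2}{|x|^{\beta}}\qquad\text{in }D .
\end{equation}

Let $\sigma\in(0,\beta/2]$ be the constant, depending only on $\cA$, given by Proposition
\ref{liou} below.

\begin{definition}
The \emph{excess} of a function $\delta$ on $D$ with $|\delta|\le2$ and $x_1\delta\ge0$ is
\[
\cE(\delta)=\sup_{R\ge1}R^{-3-2\sigma}\int_{B_R}x_1\delta\dd x .
\]
\end{definition}

\begin{lemma}\label{exc}
Let $\cE=\cE(\delta)$, $R\ge1$, $r>0$ and $g_R(x_2)=\int|\delta|\mathbf 1_{B_R}\dd x_1$. Then
\begin{gather}
\int g_R^2\dd x_2\le8\cE R^{3+2\sigma},\qquad
\int_{B_R}|\delta|\le3\cE^{\frac12}R^{2+\sigma},\qquad
\int_{D\setminus B_R}\frac{|\delta(z)|}{|z|^{2+\beta}}\dd z\le C\cE^{\frac12}R^{\sigma-\beta},
\label{e1}\\
\iint_{B_R\times B_R,\ |x-z|<r}\frac{|\delta(x)||\delta(z)|}{|x-z|^\beta}\dd x\dd z
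\le Cr^{1-\beta}\cE R^{3+2\sigma}.\label{e2}
\end{gather}
Moreover, for fixed $R$, $\sup_{B_R}|V[\delta]|\to0$ as $\cE\to0$, uniformly in $\delta$ and
$\alpha\in\cA$.
\end{lemma}

\begin{proof}
If $0\le f\le2$ on $\R$, then $\int|s|f\dd s\ge\frac18(\int f\dd s)^2$. This gives the first
bound. The second follows by the Cauchy--Schwarz inequality, and the third by summing the
second over dyadic annuli. For \eqref{e2}, use $|x-z|\ge|x_2-z_2|$ and Young's inequality.
Finally, the set $|z-x|<r$ contributes at most $Cr^{1-\beta}$ to $V[\delta](x)$ when $r<1$.
By \eqref{far} and \eqref{e1}, its complement contributes at most $C_{r,R}\cE^{1/2}$.
\end{proof}

Now let $\omega$ be an admissible solution with $|\omega|\le1$ and $\nu<\infty$. To a curve
$X(t)$, which we call a \emph{frame}, we associate
$\delta(t,x)=S(x)-\omega(t,x+X(t)e_1)$. If $X$ is Lipschitz, the velocity seen in this frame
is
\begin{equation}\label{W}
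W=u(t,\cdot+Xe_1)-X'e_1=U-V[\delta]+b(t)e_1,\qquad
b=\int_DZ(z)\,\omega(t,z+Xe_1)\dd z-X' .
\end{equation}
Let $\varphi(t,x)$ be Lipschitz, with bounded support in $\overline D$. Since $W$ is
divergence-free and tangent to the wall,
$\int_DS\,W\cdot\nabla\varphi=-2\int_0^\infty(W_1\varphi)(t,0,y)\dd y$. Testing \eqref{SQG}
with the even extension of $\varphi$ and using \eqref{nu}, we obtain, for a.e.\ $t$,
\begin{equation}\label{weak}
\ddt\int_D\delta\varphi=\int_D\delta\,(\varphi_t+W\cdot\nabla\varphi)
+2\int_0^\infty(W_1\varphi)(t,0,y)\dd y+O\big(\nu\|\varphi(t)\|_{W^{1,1}}\big).
\end{equation}

The field $U$ brings fluid toward the origin through the regions
\[
\Pi(d,r)=\{x\in D:\ |x_1|\ge x_2+d,\ |x|\le r\}.
\]
The next lemma says that smallness of $\delta$ in these regions spreads inward.

\begin{lemma}\label{sweep}
Let $0<\ell\le1$ and $0\le\eta\le1$. Let $X$ be Lipschitz, and let $t_0$ be a time from which
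the comparison principle of Definition \ref{def} holds. Suppose that $d(t)\ge\ell$ and
$r(t)\ge\frac12$ are Lipschitz on $[t_0,t_1]$ and that, for a.e.\ $t$,
\[
-\tfrac12d^{1-\beta}\le d'\le0,\qquad r'\le-2\sup_{B_{r}}|W|,\qquad
\sup_{B_r}|W-U|\le\tfrac12\ell^{1-\beta}.
\]
If $|\delta(t_0)|\le\eta$ on $\Pi(d(t_0),r(t_0))$, then
\[
|\delta(t_1)|\le\eta+C\nu(t_1-t_0)/\ell\quad\text{on }\ \Pi\big(3d(t_1),\tfrac12r(t_1)\big).
\]
\end{lemma}

\begin{proof}
We treat $x_1>0$; the other side is symmetric. Put $\xi=x_1-(x_2^2+\ell^2)^{1/2}$ and
\[
\Xi(t,x)=\chi\big(2|x|/r(t)\big)\big(1-\chi(\xi/d(t))\big).
\]
In $D$, the function $\Xi$ vanishes outside the right half of $\Pi(d,r)$ and equals $1$ on
the right half of $\Pi(3d,r/2)$.

The condition on $r'$ shows that $\partial_t+W\cdot\nabla$ applied to the first factor is
nonpositive. Where $|x|\le r$ and $d\le\xi\le2d$, we have $x_1\ge\max(|x_2|,d)$. Hence
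\eqref{Ubd} gives
\[
W\cdot\nabla\xi\le U_1+\ell^{1-\beta}\le-2x_1^{1-\beta}+\ell^{1-\beta}\le-d^{1-\beta}
\le d'\xi/d .
\]
Thus $\Xi_t+W\cdot\nabla\Xi\le0$. By \eqref{nu}, the function
$\Phi=1-(2-\eta)\Xi+C\nu(t-t_0)/\ell$, translated by $X(t)e_1$, is a barrier. It lies above
$-\omega$ at time $t_0$, and hence at time $t_1$.
\end{proof}

\section{Estimates on a Singular Quadratic Form}\label{QF}

We write $\cK_1(x,z)=K_1(x-z)-k(x,z)$, where
\[
k(x,z)=\frac{x_2+z_2}{|x-\bar z|^{2+\beta}} .
\]
The first kernel is antisymmetric, while $k$ is symmetric and positive. The following
estimate requires no smallness.

\begin{proposition}\label{calib}
Let $f$ have bounded support in $\overline D$, with $|f|\le2$ and $x_1f\ge0$. Then
\[
\iint k(x,z)f(x)f(z)\dd x\dd z\le\int|f||U_1|\dd x-2\cG(f),
\]
where
\[
\cG(f)=\iint_{0<z_1/x_1<1}k(x,z)\,|f(x)|\,\big(2-|f(z)|\big)\dd z\dd x\ge0 .
\]
\end{proposition}

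\begin{proof}
Pairs with $x_1z_1<0$ give a nonpositive contribution. By the symmetry of $k$, the remaining
pairs give $2\iint_{0<z_1/x_1<1}k\,|f(x)||f(z)|$. Write $|f(z)|=2-(2-|f(z)|)$. Since
$\int_0^\infty k\dd z_2=G(x_1-z_1,x_2)$, formula \eqref{U} gives
$4\int_{0<z_1/x_1<1}k\dd z=|U_1(x)|$, and the claim follows.
\end{proof}

We now localize this estimate for a solution.

\begin{proposition}\label{energy}
Let $X$ be Lipschitz and $R\ge1$. Let $w(t,x)$ and $\psi(t,x)$ be Lipschitz functions
supported in $|x|\le2R$, with $0\le w\le\psi\le1$ and $w=\psi^2$ on $\partial D$. Then, for
a.e.\ $t$,
\begin{equation}\label{master}
\begin{split}
\ddt\int x_1\delta\,w+2\cG(\psi\delta)\le{}&\int x_1\delta\,(w_t+W\cdot\nabla w)
+\int(\psi-w)|\delta||U_1|+b\int\delta w\\
&+\iint N(x,z)\delta(x)\delta(z)\dd x\dd z+C\nu\|x_1w\|_{W^{1,1}} .
\end{split}
\end{equation}
The kernel $N$ depends only on $w(t)$, $\psi(t)$ and $\alpha$. It is symmetric and continuous
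off the diagonal of $\overline D\times\overline D$, and it vanishes if $|x|,|z|>2R$. If $L$
bounds $|\nabla w|+|\nabla\psi|$, then
\begin{equation}\label{Nbd}
|N(x,z)|\le
\begin{cases}
CL|x-z|^{-\beta}+C(1+|x|)^{-1-\beta}+C(1+|z|)^{-1-\beta},&|x|,|z|\le4R,\\
CR|z|^{-2-\beta},&|x|\le2R,\ |z|\ge4R.
\end{cases}
\end{equation}
\end{proposition}

\begin{proof}
Take $\varphi=x_1w$ in \eqref{weak}. The line integral vanishes, and it remains to estimate
\[
\int\delta wW_1=-\int w|\delta||U_1|-\int\delta w\,V_1[\delta]+b\int\delta w .
\]
The middle term is an absolutely convergent double integral. After symmetrization it equals
$\iint\big(\psi(x)\psi(z)k(x,z)+N(x,z)\big)\delta(x)\delta(z)$, where
\[
\begin{split}
N(x,z)={}&-\frac{w(x)-w(z)}2K_1(x-z)+\Big(\frac{w(x)+w(z)}2-\psi(x)\psi(z)\Big)k(x,z)\\
&+\frac{w(x)Z(z)+w(z)Z(x)}2 .
\end{split}
\]
Proposition \ref{calib} with $f=\psi\delta$ now gives \eqref{master}.

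The coefficient of $k$ in $N$ vanishes when $x=z\in\partial D$, so it is bounded by
$CL|x-\bar z|$. Since $|x-\bar z|\ge|x-z|$, this yields the first bound in \eqref{Nbd}. For
$|z|\ge4R$ we have $N=-\frac12w(x)(\cK_1(x,z)-\cK_1(0,z))$, and \eqref{far} yields the second.
\end{proof}

A first consequence is that the cross is stable on bounded time intervals, up to translation.

\begin{proposition}\label{stab}
There is a Lipschitz frame with $X(0)=0$ and $b\equiv0$. In this frame,
\[
\cE(\delta(t))\le Ce^{Ct}\big(\cE(\delta(0))+\nu\big).
\]
\end{proposition}

\begin{proof}
By \eqref{W}, the condition $b=0$ is an ordinary differential equation for $X$. Its right
side is bounded, and Lipschitz in $X$, because $\omega$ is bounded in $L^1$.

Apply \eqref{master} with $\psi=\chi(|x|/R)$ and $w=\psi^2$, and write $\cE=\cE(\delta(t))$.
By \eqref{Vbd} and \eqref{Ubd}, the first two terms on the right are at most
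$CR^{-\beta}\int_{B_{2R}}x_1\delta$. By \eqref{e1},
$\int_{B_{4R}}|\delta|(1+|z|)^{-1-\beta}\le C\cE^{1/2}R^{1+\sigma-\beta}$. Hence \eqref{Nbd}
with $L=C/R$ and Lemma \ref{exc} bound the term with $N$ by $C\cE R^{3+2\sigma-\beta}$. The
last term is at most $C\nu R^3$. Therefore
\[
\cE(\delta(t))\le C\cE(\delta(0))+C\int_0^t\big(\cE(\delta(s))+\nu\big)\dd s .
\]
The excess is always bounded by a constant, so Gronwall's inequality applies.
\end{proof}

\section{Estimates via the Mellin Transform}\label{Mellin}

In Section \ref{proofs} we shall see that a small displacement $x_1=h(t,y)$ of the front at
height $y$ obeys the linear equation
\begin{equation}\label{lin}
\partial_tIh+\cT h=b(t)y,\qquad y>0,
\end{equation}
where $Ih(y)=\int_0^yh(z)\dd z$ and
\[
\cT h(y)=U_2(0,y)h(y)-2\int_0^\infty\big(G(y-z)-G(y+z)+yZ(0,z)\big)h(z)\dd z .
\]
This section shows that translations are the only solutions for all negative times which
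grow at most slightly faster than $y$.

\begin{proposition}\label{liou}
There exists $\sigma\in(0,\beta/2]$, depending only on $\cA$, with the following property.
Let $b\in L^\infty(-\infty,0)$, and let $h:(-\infty,0]\to L^2_{\rm loc}([0,\infty))$ be weakly
continuous with
\begin{equation}\label{growth}
\sup_{t\le0}\ \sup_{R\ge1}\ R^{-3-2\sigma}\int_0^R h(t,y)^2\dd y<\infty .
\end{equation}
If \eqref{lin} holds in distributions on $(-\infty,0)\times(0,\infty)$, then $h(t,\cdot)$ is
constant for each $t$.
\end{proposition}

We begin with the symbol of $\cT$. For $-2<\re p<\beta$ let
\[
c(p)=\int_0^\infty\big(G(1-z)-G(1+z)\big)z^p\dd z,\qquad m(p)=2\big(c(0)-c(p)\big).
\]
One has $c(0)=\frac2{\beta(1-\beta)}$, so that $U_2(0,y)=2c(0)y^{1-\beta}$.

\begin{lemma}\label{symbol}
The function $m$ extends meromorphically to $\mathbb C$. There is $\sigma\in(0,\beta/2]$,
depending only on $\cA$, such that the following holds with $p_0=1+2\sigma$.
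\begin{enumerate}[\rm(i)]
\item In the strip $-\frac12\le\re p\le p_0$, the only zero of $m$ is $p=0$ and the only pole
is $p=\beta$. Both are simple, and $m(p)\to2c(0)$ as $|\im p|\to\infty$ in the strip.
\item On the line $\re p=p_0$, the function $\re\big((p+1)m(p)\big)$ has a positive lower
bound.
\end{enumerate}
\end{lemma}

\begin{proof}
For $-1<\re p<\beta-1$ we may split the integral into Beta functions:
\[
\begin{split}
\beta c(p)&=\mathrm B(p+1,1-\beta)+\mathrm B(\beta-p-1,1-\beta)-\mathrm B(p+1,\beta-p-1)\\
&=\frac{2\Gamma(1-\beta)\Gamma(1+p)}{\Gamma(2+p-\beta)}\,
\frac{\sin\frac{\pi\beta}2\,\cos\frac{\pi p}2}{\sin\frac{\pi(\beta-p)}2}.
\end{split}
\]
Put $\vartheta=\frac{1-\beta}2$ and $Q(z)=\Gamma(z)/\Gamma(z+\vartheta)$. The reflection,
duplication and product formulas for $\Gamma$ give
\begin{equation}\label{prod}
c(p)=C_\beta\,Q\Big(1+\frac p2\Big)Q\Big(\frac{\beta-p}2\Big)
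=C_\beta'\prod_{n\ge0}\frac{1-s^2/(s_n+1-\beta)^2}{1-s^2/s_n^2},
\end{equation}
where $s=p+1-\frac\beta2$, $s_n=1+\frac\beta2+2n$ and $C_\beta,C'_\beta>0$. This is the
meromorphic extension. The only pole with $-\frac12\le\re p\le2$ is the simple pole
$p=\beta$. By Stirling's formula, $c(p)=O(|\im p|^{\beta-1})$ at infinity in this strip,
uniformly for $\alpha\in\cA$.

If $\im s^2>0$, the argument of the $n$th factor in \eqref{prod} is the angle under which
the interval $[s_n^2,(s_n+1-\beta)^2]$ is seen from $s^2$. These intervals are disjoint, so
the sum of the angles lies in $(0,\pi)$. Since $\re s>0$ for $\re p\ge-\frac12$, we conclude
that
\begin{equation}\label{herg}
\im p\cdot\im c(p)>0\qquad\text{if }\re p\ge-\tfrac12\text{ and }\im p\ne0 .
\end{equation}
Hence the zeros of $m$ in this half-plane are real. For $p\in[-\frac12,\beta)$, every factor
of the product is positive and has positive derivative. So $p=0$ is the only zero of $m$
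there, and it is simple. For $p\in(\beta,1]$ we have $c(p)\le0$, so $m(p)\ne0$.

Next, $Q(z)=\Gamma(\vartheta)^{-1}\int_0^1t^{z-1}(1-t)^{\vartheta-1}\dd t$ for $\re z>0$. Thus
$|Q(z)|\le Q(\re z)$, and $Q$ is strictly decreasing on $(0,\infty)$. Let $\re p=1$ and
$z=\frac{\beta-p}2$. Then $\re z=-\vartheta$, and therefore
$|Q(z)|=|\frac{z+\vartheta}z|\,|Q(z+1)|\le Q(\frac{1+\beta}2)$. It follows that
\[
\frac{|c(p)|}{c(0)}\le\frac{Q(\frac32)\,Q(\frac{1+\beta}2)}{Q(1)\,Q(\frac\beta2)}<1
\qquad\text{for }\re p=1 .
\]
By continuity in $(\beta,p)$ and the decay at infinity, there are $\lambda<1$ and a small
$\sigma>0$, depending only on $\cA$, such that $|c(p)|\le\lambda c(0)$ for
$1\le\re p\le1+2\sigma$. This completes the proof of (i). On the line $\re p=p_0$,
\eqref{herg} gives
\[
\tfrac12\re\big((p+1)m(p)\big)=(p_0+1)\big(c(0)-\re c(p)\big)+\im p\cdot\im c(p)
\ge2(1-\lambda)c(0),
\]
which is (ii).
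\end{proof}

For real $q$, let $H_q$ be the Hilbert space of functions on $(0,\infty)$ with
$y^{-q}f\in L^2(\mathrm dy/y)$. The Mellin transform
$\hat f(p)=\int_0^\infty f(y)y^{-p-1}\dd y$ identifies $H_q$ with $L^2$ of the line
$\re p=q$. By the Paley--Wiener theorem, it identifies $H_q\cap H_{q'}$ with the Hardy class of
the strip $q<\re p<q'$, that is, with the holomorphic functions whose $L^2$ norms on vertical
lines are bounded.

Let $\cT_0$ and $\cT_1$ be defined like $\cT$, with $Z(0,z)$ replaced by $0$ and by
$-2z^{-1-\beta}$, respectively. Up to powers of $y$, the operators $I$, $\cT_0$ and $\cT_1$
are convolutions in $\log y$. Young's inequality shows that
\[
I:H_q\to H_{q+1}\ \ (q>-1),\qquad
\cT_0:H_{-1/2}\to H_{1/2-\beta},\qquad \cT_1:H_{p_0}\to H_{p_0+1-\beta}
\]
are bounded, and on the corresponding lines
\begin{equation}\label{mult}
\widehat{If}(p+1)=\frac{\hat f(p)}{p+1},\qquad
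\widehat{\cT_if}(p+1-\beta)=m(p)\hat f(p),\quad i=0,1 .
\end{equation}
For $i=1$ we have used that, when $\beta<\re p<2+\beta$, the extension of $c(p)$ equals
$\int_0^\infty(G(1-z)-G(1+z)-2z^{-1-\beta})z^p\dd z$.

\begin{proof}[Proof of Proposition \ref{liou}]
It suffices to treat the convolutions of $h$ and $b$ in time with smooth functions supported
in $(0,1)$. So we may assume that all time derivatives of $h$ satisfy \eqref{growth} and that
all derivatives of $b$ are bounded.

\emph{Step 1: behavior at the wall.} Let $g=h\mathbf 1_{(0,1)}$. We say that $(\mathrm P_q)$
holds if, for every $i\ge0$, $\partial_t^ig$ is the sum of a bounded multiple of
$\mathbf 1_{(0,1)}$ and a bounded element of $H_q$, uniformly in $t$. By \eqref{growth},
$(\mathrm P_{-1/2})$ holds. We claim that $(\mathrm P_q)$ implies $(\mathrm P_{q'})$ whenever
$-\frac12\le q<q'\le\min(q+\beta,p_0)$ and $q'\ne0$. Time derivatives of $h$ solve the same
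equation, so it is enough to consider $i=0$.

For $y<\frac12$ and $z>1$ we have $G(y-z)-G(y+z)=2yz^{-1-\beta}+O(y^3z^{-3-\beta})$. Hence,
on $(0,\frac12)$, $\cT(h-g)$ is a bounded multiple of $y$ plus $O(y^3)$. By $(\mathrm P_q)$,
$I\partial_th$ is there a bounded multiple of $y$ plus a bounded element of $H_{q+1}$. Also
$\cT g=\cT_0g$, and this function is bounded in $H_{1/2-\beta}$. Thus \eqref{lin} gives
\[
\cT_0g=\tilde b\,y\mathbf 1_{(0,1)}+v,
\]
with $\tilde b$ bounded and $v$ bounded in $H_{1/2-\beta}\cap H_{q'+1-\beta}$. Note that on
$(\frac12,\infty)$ the first of these norms controls the second. By \eqref{mult},
\[
\hat g(p)=\frac1{m(p)}\Big(\frac{\tilde b}{\beta-p}+\hat v(p+1-\beta)\Big)
\qquad\text{on }\re p=-\tfrac12 .
\]
By Lemma \ref{symbol}(i), the right side is holomorphic for $-\frac12<\re p<q'$, except for at
most a simple pole at $0$ when $q'>0$. Its residue is bounded uniformly in $t$. The transform
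of $\mathbf 1_{(0,1)}$ is $-1/p$. After subtracting a bounded multiple of it, we obtain a
bounded element of the Hardy class of the strip. This proves $(\mathrm P_{q'})$.

After finitely many steps we reach $(\mathrm P_{p_0})$. Since $p_0>1+\sigma$, \eqref{growth}
controls the $H_{p_0}$ norm on $(1,\infty)$. Therefore $h=a(t)+f$, where $a$ is smooth and $f$
is bounded in $H_{p_0}$ together with all its time derivatives.

\emph{Step 2: a weighted energy.} The functions $I1$, $\cT1$ and $(\cT-\cT_1)f$ are multiples
of $y$. By \eqref{lin}, so is $If_t+\cT_1f$. Near $y=0$ this last function belongs to
$H_{p_0+1-\beta}$, and $y$ does not. Hence
\[
\Psi:=If_t=-\cT_1f ,
\]
and $\Psi$ and its time derivatives are bounded in $H_{p_0+1}\cap H_{p_0+1-\beta}$. Put
\[
Y(t)=\int_0^\infty\Psi^2y^{\beta-2p_0-3}\dd y\le\|\Psi\|_{H_{p_0+1}}\|\Psi\|_{H_{p_0+1-\beta}}
\le C_h\|\Psi\|_{H_{p_0+1}} .
\]
Since $\Psi_t=-\cT_1f_t$, \eqref{mult} gives
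$\widehat{\Psi_t}(p+1-\beta)=-(p+1)m(p)\hat\Psi(p+1)$ for $\re p=p_0$. By Plancherel's
theorem and Lemma \ref{symbol}(ii),
\[
Y'=-\frac1\pi\int_{\re p=p_0}\re\big((p+1)m(p)\big)|\hat\Psi(p+1)|^2\,|\mathrm dp|
\le-c_1\|\Psi\|_{H_{p_0+1}}^2\le-c_2Y^2
\]
with $c_1,c_2>0$. A nonnegative solution of this inequality on $(-\infty,0]$ vanishes
identically. Thus $\cT_1f=0$. Since $m$ has no zero on the line $\re p=p_0$, we get $f=0$.
\end{proof}

\section{Proof of Main Theorems}\label{proofs}

\subsection{Proof of Theorem \ref{th1}}

The main step is the passage from one scale to the next.

\begin{proposition}\label{step}
There are positive constants $\kappa\le\frac18$, $d_*\le\frac1{50}$, $\eps\le\frac12$, $M$
and $C_*$, depending only on $\cA$, with the following property. Let $\omega$ be an admissible
solution with $|\omega|\le1$, and let $\nu,\eta\le\eps^3$. Suppose that in some continuous
frame $X^\circ$ the difference $\delta^\circ$ satisfies
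\begin{equation}\label{hyp}
\cE(\delta^\circ(t))\le\eps^2,\qquad|\delta^\circ(t)|\le\eta\ \text{ on }\Pi(d_*,2),
\qquad\text{for }t\in[t_-,t_+].
\end{equation}
Then there is a Lipschitz frame $X$ with $|X-X^\circ|\le\frac1{100}$ in which
\begin{equation}\label{concl}
\cE\big(\delta(t,\kappa\,\cdot)\big)\le\eps^2,\qquad
|\delta(t)|\le\eta+C_*\nu\ \text{ on }\Pi(\kappa d_*,\tfrac14),
\qquad\text{for }t\in[t_-+M,t_+].
\end{equation}
\end{proposition}

\begin{proof}
The constants $\eps$ and $M$ are chosen last. All other constants are independent of them.

\emph{Step 1: the new frame.} Let $\chi_1(x_1)=\chi(16|x_1|)$. Let $\mathcal D$ be the set of
$\varphi\in C_c^\infty([0,\infty))$ which are constant near $0$, and write
$\tilde\varphi(x)=\chi_1(x_1)\varphi(x_2)$. Fix $\varphi_0\in\mathcal D$ with
$\int\varphi_0=1$, and put
\[
\Theta(t,a)=\int_D\omega(t,x+ae_1)\tilde\varphi_0(x)\dd x .
\]
For $|a-X^\circ(t)|\le\frac1{16}$, \eqref{e1} gives $\Theta=2(a-X^\circ)+O(\eps)$ and
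$\partial_a\Theta=2+O(\eps)$. For small $\eps$, $\Theta(t,\cdot)$ therefore has exactly one
zero $X(t)$ in this interval, and $|X-X^\circ|\le C\eps$. Since $\Theta$ is Lipschitz in $t$
and $X^\circ$ is continuous, $X$ is Lipschitz. In this frame,
\begin{equation}\label{orth}
\int_D\delta(t)\tilde\varphi_0=0 .
\end{equation}
With $a=X-X^\circ$ we have, pointwise,
\[
(x_1-a)\,\delta(x-ae_1)\le x_1\delta^\circ(x)+|a||\delta^\circ(x)|+2|a|\mathbf 1_{|x_1|\le|a|}.
\]
Together with \eqref{e1}, this gives
\begin{equation}\label{C2}
\cE(\delta(t))\le C_2\eps^2\qquad\text{for }t\in[t_-,t_+].
\end{equation}

On the axis $x_1=0$ we have $W_1=b-V_1[\delta]$. For $\varphi\in\mathcal D$, an integration by
parts in $y$ turns \eqref{weak} into
\begin{equation}\label{mom}
\ddt\int\delta\tilde\varphi=\int\delta\,W\cdot\nabla\tilde\varphi+2b\int_0^\infty\varphi\dd y
-2\int\delta F_\varphi+O_\varphi(\nu),
\end{equation}
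where
\[
F_\varphi(z)=\int_0^\infty\big(G(z_1,y-z_2)-G(z_1,y+z_2)+yZ(z)\big)\varphi'(y)\dd y .
\]
The function $F_\varphi$ is continuous on $\overline D$ because $\beta<1$, and it is
$O(|z|^{-2-\beta})$ at infinity by \eqref{far}. Taking $\varphi=\varphi_0$ and using
\eqref{orth} and \eqref{e1}, we find $|b|\le C\eps(1+|b|)+C\nu$. Hence
\begin{equation}\label{b}
|b|\le C\eps .
\end{equation}
By \eqref{W} and Lemma \ref{exc}, it follows that $W-U\to0$ as $\eps\to0$, uniformly in $t$
and on bounded sets.

\emph{Step 2: the incoming fluid.} Let $C_0\ge1$ bound $|U|+1$ on $B_1$, and let
$\tau=1/(8C_0)$. Fix $d_*\le\frac1{50}$ so that $(2d_*)^\beta\le\beta\tau/2$ for all
$\alpha\in\cA$. We claim that if $0<\ell\le d_*$ and $\eps$ is small, depending on $\ell$,
then
\begin{equation}\label{pure}
|\delta(t)|\le\eta+C\nu/\ell\quad\text{on }\Pi(3\ell,\tfrac14),\qquad t\in[t_-+1,t_+].
\end{equation}
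Indeed, choose $t_0\in[t-2\tau,t-\tau]$ from which the comparison principle holds. For small
$\eps$, \eqref{hyp} gives $|\delta(t_0)|\le\eta$ on $\Pi(2d_*,1)$. Now apply Lemma
\ref{sweep} on $[t_0,t]$ with
\[
r(s)=1-2C_0(s-t_0),\qquad
d(s)^\beta=\max\big\{(2d_*)^\beta-\tfrac\beta2(s-t_0),\ \ell^\beta\big\}.
\]

\emph{Step 3: reduction to a small ball.} Put $\tau_1=\frac1{100}$, and fix $r_0>0$ with
$r_0^\beta\le\tau_1$ for all $\alpha\in\cA$. Fix $\kappa\le\min(\frac18,r_0)$ with
$C_2\kappa^{2\sigma}\le r_0^{3+2\sigma}$. The second part of \eqref{concl} is then
\eqref{pure} with $\ell=\kappa d_*/3$. The first part says that
\[
\int_{B_{\kappa R}}x_1\delta\le\eps^2\kappa^3R^{3+2\sigma}\qquad\text{for all }R\ge1 .
\]
If $\kappa R\ge r_0$, then by \eqref{C2} the left side is at most
$C_2\eps^2(\kappa R/r_0)^{3+2\sigma}$, which suffices. So it remains to prove that, for small
$\eps$ and $M=1/\eps$,
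\begin{equation}\label{goal}
\int_{B_{r_0}}x_1\delta(t)\le\kappa^3\eps^2\qquad\text{for }t\in[t_-+M,t_+].
\end{equation}

Suppose not. Then there are $\eps_j\to0$, exponents $\alpha_j\in\cA$, dissipations and
solutions for which the hypotheses hold and \eqref{goal} fails. We translate time so that it
fails at $t=0$. The estimates of Step 1 then hold on $[-1/\eps_j,0]$. We may assume that
$\alpha_j$ converges. All bounds are uniform in $\alpha$, and $U$, $F_\varphi$ and the kernels
$N$ used below converge locally uniformly along the sequence (the last ones off the
diagonal). We therefore omit the index $j$, and $o(\cdot)$ refers to $j\to\infty$.

\emph{Step 4: the front is straight to first order.} By \eqref{C2} and \eqref{e1}, the
measures $\delta(t)\dd x/(2\eps)$ have locally bounded total variation. The projections of
their variations to the $x_2$ variable are locally bounded in $L^2$. Their variation on
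$B_R\cap\{|x_1|\ge r\}$ is at most $C_R\eps/r$. By \eqref{mom} and \eqref{b}, their integrals
against each $\tilde\varphi$ are uniformly Lipschitz in $t$. Hence, along a subsequence, they
converge weakly on compact subsets of $\overline D$, for every $t\le0$, to a measure
$h(t,y)\dd y$ on the axis $x_1=0$. The function $h$ is weakly continuous and satisfies
\eqref{growth}. We may also assume that $b/\eps\to b_\infty$ weakly-$*$ in $L^\infty$ on
bounded intervals, with $|b_\infty|\le C$.

Divide \eqref{mom} by $2\eps$ and pass to the limit. The third bound in \eqref{e1} controls
the tail of the term with $F_\varphi$. We obtain
\[
\ddt\int_0^\infty h\varphi\dd y=\int_0^\infty(\cT h-b_\infty y)\varphi'\dd y .
\]
Here $\int h\varphi=-\int(Ih)\varphi'$, and $\varphi'$ is an arbitrary element of
$C_c^\infty(0,\infty)$. So $h$ solves \eqref{lin}. By Proposition \ref{liou}, $h(t,\cdot)$ is
constant, and by \eqref{orth} the constant is zero. Thus
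\begin{equation}\label{w0}
\delta(t)/\eps\rightharpoonup0\quad\text{as measures on compact subsets of }\overline D,
\text{ for every }t\le0 .
\end{equation}

\emph{Step 5: the error terms.} Weak convergence does not yet control $\int x_1\delta$, since
the front could be thick or rapidly oscillating. We return to \eqref{master} on $[-1,0]$ with
\[
\psi=\chi_1(x_1)q(t,x_2),\qquad w=\chi_1(x_1)^2q(t,x_2),
\]
where $q$ is Lipschitz, $0\le q\le1$, $q(t,0)=1$, and $q=0$ for $x_2\ge\frac1{32}$. These
functions are supported in $|x|\le\frac14$.

By \eqref{pure}, for every fixed $s>0$ we have
\begin{equation}\label{pure2}
|\delta|=O_s(\eps^3)\quad\text{on }\ \Pi(s,\tfrac14).
\end{equation}
For $s\le\frac1{32}$ this covers the part of the support where $\chi_1\ne1$. So the terms
containing $\psi-w$ or $\chi_1'$ are $o(\eps^2)$, and so is the term containing $\nu$. By
\eqref{b} and \eqref{w0}, $b\int\delta w=o(\eps^2)$.

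Next, $\iint N\delta\delta=o(\eps^2)$. Indeed, by \eqref{Nbd} and Lemma \ref{exc}, the
region $|x-z|<r$ contributes at most $C_qr^{1-\beta}\eps^2$, and the region $|x|+|z|>R$ at
most $CR^{\sigma-\beta}\eps^2$ for large $R$. After cutting off these regions we are left with
a continuous compactly supported kernel, to which \eqref{w0} applies.

All these terms are $O_q(\eps^2)$ uniformly in $t$. By dominated convergence,
\begin{equation}\label{red}
\ddt\int x_1\delta\,w+2\cG(\psi\delta)\le\int x_1\delta\,\chi_1^2\,(q_t+W_2\partial_2q)+e(t),
\qquad\int|e(t)|\dd t=o(\eps^2).
\end{equation}

\emph{Step 6: the excess does not stay at the origin.} Take $q=\chi(64x_2)$. Integrating
\eqref{red} and using \eqref{C2}, we get $\int_{-1}^0\cG(\psi\delta)\dd t\le C\eps^2$.

Let $r\le\frac1{64}$ and $x\in B_r$, so that $\psi(x)=1$. On the rectangle
$\mathcal R_x=\{z:0<z_1/x_1<1,\ \sqrt r<z_2<2\sqrt r\}$ we have
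$k(x,z)\ge r^{-(1+\beta)/2}/C$. By the first bound in \eqref{e1},
\[
\int_{\mathcal R_x}\big(2-|\psi\delta|\big)\dd z\ge2|x_1|\sqrt r-C_3\eps r^{1/4}
\ge|x_1|\sqrt r\qquad\text{if }|x_1|\ge C_3\eps r^{-1/4}.
\]
The points of $B_r$ with $|x_1|<C_3\eps r^{-1/4}$ contribute at most $C\eps^2\sqrt r$ to
$\int x_1\delta$. Hence $\int_{B_r}x_1\delta\le Cr^{\beta/2}\cG(\psi\delta)+C\eps^2\sqrt r$,
and so
\begin{equation}\label{core}
\int_{-1}^0\int_{B_r}x_1\delta\dd x\dd t\le Cr^{\beta/2}\eps^2 .
\end{equation}

\emph{Step 7: the rest is carried away from the wall.} Fix a small $s>0$, with
$2s^\beta\le\tau_1$ and $r:=3\cdot2^{1/\beta}s\le\frac1{64}$. For $t_1\in[-2\tau_1,-\tau_1]$
and $t\in[t_1,0]$ take
\[
q(t,y)=\chi\Big(\frac{y^\beta-(t-t_1)}{s^\beta}\Big).
\]
This function vanishes for $y^\beta\ge3\tau_1$, and hence for $y\ge\frac1{32}$. Its
derivatives are supported in $y\ge s$. At a point of the support with $x_2\ge s$ which lies
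outside $\Pi(s,\frac14)$, we have $|x_1|\le2x_2$. There \eqref{Ubd} gives
\[
\beta x_2^{\beta-1}W_2\ge4/\sqrt5-o(1)\ge1,\qquad\text{and thus}\quad q_t+W_2\partial_2q\le0 .
\]
On $\Pi(s,\frac14)$ we use \eqref{pure2}. So the integral on the right side of \eqref{red} is
at most $o(\eps^2)$.

At $t=0$ we have $w=1$ on $B_{r_0}$. At $t=t_1$, the function $w$ vanishes outside
$B_r\cup\Pi(s,\frac14)$. We integrate \eqref{red} from $t_1$ to $0$ and average over $t_1$,
using dominated convergence once more. With \eqref{core} we obtain
\[
\int_{B_{r_0}}x_1\delta(0)\le\frac1{\tau_1}\int_{-1}^0\int_{B_r}x_1\delta\dd x\dd t+o(\eps^2)
\le Cs^{\beta/2}\eps^2+o(\eps^2),
\]
where $C$ does not depend on $s$. For small $s$ and large $j$, this contradicts the failure of
\eqref{goal}.
\end{proof}

We can now prove Theorem \ref{th1}. The function $A^{-1}\omega(\rho^\beta t/A,\rho x)$ is an
admissible solution for the kernel $A^{-1}\rho^{2+\beta}J(\rho z)$. So we may assume that
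$A=\rho=1$. We take the constants of Proposition \ref{step} and set
$T=\max_{\alpha\in\cA}M/(1-\kappa^\beta)$. Let $\omega$ be admissible on $[0,t_+]$, where
$T\le t_+\le2T$.

Let $\omega^n(t,x)=\omega(\kappa^{n\beta}t,\kappa^nx)$. Its dissipation has strength
\[
\nu_n=\kappa^{n\beta}\int\min(\kappa^{-n}|z|,1)J(z)\dd z .
\]
Since $0<\beta<1$, we have $\sum_n\kappa^{n\beta}\min(\kappa^{-n}|z|,1)\le C\min(|z|,1)^\beta$.
Hence \eqref{small} gives
\begin{equation}\label{sum}
\sum_{n\ge0}\nu_n\le C\eps_* .
\end{equation}

We first verify \eqref{hyp} on $[0,t_+]$ in the frame $X_0$ of Proposition \ref{stab}. By
\eqref{data}, the quantity $R^{-3-2\sigma}\int_{B_R}x_1\delta(0)$ is at most $C\eps_*$ for
$1\le R\le1/\eps_*$. For larger $R$ it is at most $C\eps_*^{2\sigma}$. By Proposition
\ref{stab}, $\sup_{[0,t_+]}\cE(\delta)\to0$ as $\eps_*\to0$, and so $W-U\to0$ on bounded
sets. By \eqref{Vbd}, $|W|\le C_1(1+|x|)$. Apply Lemma \ref{sweep} from time $0$, with
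$d\equiv\ell=d_*/3$ and with $r'=-2C_1(1+r)$, $r(2T)=4$. For small $\eps_*$ we obtain
\eqref{hyp} with $\eta=\eta_0:=C\eps_*$.

Put $\eta_{n+1}=\eta_n+C_*\nu_n$, $t_0=0$ and $t_{n+1}=t_n+M\kappa^{n\beta}$, so that
$t_n\le T$. By \eqref{sum}, we can fix $\eps_*$ so small that $\eta_n,\nu_n\le\eps^3$ for all
$n$. Since $\kappa\le\frac18$, the conclusion \eqref{concl} for $\omega^n$ implies the
hypothesis \eqref{hyp} for $\omega^{n+1}$. Thus Proposition \ref{step} applies to every
$\omega^n$. In the original variables we obtain frames $X_n$ such that, at time $t_+$,
$|X_{n+1}-X_n|\le\kappa^n/100$ and
\begin{equation}\label{alln}
|S(x)-\omega(t_+,x+X_{n+1}e_1)|\le\eta_{n+1}\le\tfrac12
\qquad\text{on }\Pi\big(\kappa^{n+1}d_*,\tfrac14\kappa^n\big).
\end{equation}

Let $X=\lim X_n(t_+)$, so that $|X-X_{n+1}|\le\kappa^{n+1}/50$. Suppose that
$0<2x_2\le|x_1|$ and $\kappa^{n+1}/8\le|x|\le\kappa^n/8$. Then
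$|x_1|-x_2\ge|x|/\sqrt5\ge\kappa^{n+1}/18$. Hence $x+(X-X_{n+1})e_1$ lies in the region in
\eqref{alln}, on the same side as $x$. Since $n\ge0$ is arbitrary, \eqref{jump} follows.
\qed

\subsection{Proof of Theorem \ref{th2}}

Part (ii) is proved in Appendix \ref{app}.

\emph{Part} (i). Let $E$ be the space of complex functions in $L^1\cap C_0(\R^2)$ which are
even in $x_2$. For $0<r\le\frac14$, consider those $f\in E$ for which the map
$(a,b)\mapsto f(x_1+a,e^bx_2)$ extends to a bounded holomorphic $E$-valued function on the
bidisc $|a|,|b|<r$. Let $|f|_r$ be the supremum of the norm of this extension. The fields
$\cZ=(\partial_1,x_2\partial_2)$ act on the extension as $(\partial_a,\partial_b)$. We put
$\|f\|_r=|f|_r+|\cZ f|_r$. Cauchy's estimate gives
\begin{equation}\label{cauchy}
\|\cZ f\|_{r'}\le C(r-r')^{-1}\|f\|_r\qquad\text{for }r'<r .
\end{equation}

Convolution with a kernel $H(z)$ acts on the extension as convolution with
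$e^bH(z_1,e^bz_2)$. For $|b|\le\frac14$ we have $\re(z_1^2+e^{2b}z_2^2)\ge\frac12|z|^2$. If
$H$ is a heat kernel, the new kernel and its $b$-derivative are therefore bounded in $L^1$,
uniformly in the time parameter. By subordination, $e^{-t\cL}$ is an average of the operators
$e^{s\Delta}$, $s\ge0$, with respect to a probability measure. Hence
$\|e^{-t\cL}f\|_r\le C\|f\|_r$. By Vitali's theorem, $t\mapsto e^{-t\cL}f$ is continuous in
each norm $\|\cdot\|_{r'}$ with $r'<r$.

If $H=K$, the new kernel and its $b$-derivative are bounded by $C|z|^{-1-\beta}$. So the
velocity $u[f]$ has a holomorphic extension with values in the bounded continuous functions.
This extension and its first derivatives in $(a,b)$ are bounded by $C\|f\|_r$. Since $u[f]$ is
divergence-free and tangent to the wall,
\[
\mathcal B(f,g):=u[f]\cdot\nabla g=u_1[f]\,\partial_1g
-\Big(\int_0^1u_1[\partial_1f](x_1,\lambda x_2)\dd\lambda\Big)\,x_2\partial_2g .
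\]
The Leibniz rule now gives
\begin{equation}\label{bil}
\|\mathcal B(f,g)\|_r\le C\big(\|f\|_r\|\cZ g\|_r+\|\cZ f\|_r\|g\|_r\big).
\end{equation}

Let $\Lambda>0$ and $\varrho(r,t)=\frac14-r-\Lambda t$. Consider functions $v(t)$ which are
continuous in the norm $\|\cdot\|_r$ wherever $\varrho(r,t)>0$, and for which
$[v]=\sup_{\varrho>0}\varrho^{1/2}\|v(t)\|_r$ is finite. Put
$\mathcal Iv(t)=\int_0^te^{-(t-s)\cL}v(s)\dd s$. Using \eqref{cauchy} between the radii $r$
and $r+\frac12\varrho(r,s)$, we get
\[
\|\mathcal Iv(t)\|_r\le\frac C\Lambda[v],\qquad
\|\cZ\mathcal Iv(t)\|_r\le C[v]\int_0^t\varrho(r,s)^{-3/2}\dd s
\le\frac C\Lambda[v]\,\varrho(r,t)^{-1/2}.
\]
For the given data, $\|\omega_0\|_{1/4}+\|\cZ\omega_0\|_{1/4}<\infty$. The second
$b$-derivatives of the dilated heat kernels are also bounded in $L^1$, so the same norms of
$e^{-t\cL}\omega_0$ are bounded uniformly in $t$. Set $\omega=e^{-t\cL}\omega_0-\mathcal Iv$.
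By \eqref{bil}, the map $v\mapsto\mathcal B(\omega,\omega)$ is a contraction of a large ball
for the norm $[\,\cdot\,]$, once $\Lambda$ is large.

The fixed point gives a real weak solution which is continuous in the norm
$\|\cdot\|_{1/8}$ on $[0,T_0]$, where $T_0=1/(16\Lambda)$. By \eqref{cauchy}, all derivatives
$\cZ^i\omega$ are bounded and continuous. In particular $\omega$ is smooth in $x$ away from
the wall. Hence $\cL\omega$ and $\omega_t$ are locally bounded there, and $\omega$ is
classical.

\emph{Part} (iii). Let $\phi_j$ be radial mollifiers, and solve on $\R^2$
\begin{equation}\label{approx}
\partial_t\omega_j+u_j\cdot\nabla\omega_j+\cL\omega_j=\tfrac1j\Delta\omega_j,\qquad
u_j=\phi_j*K*(\sgn(x_2)\omega_j),\qquad\omega_j(0)=\phi_j*\omega_0 .
\end{equation}
The $L^1$ and $L^\infty$ norms do not increase. So the solutions are global, smooth and even
in $x_2$, and $u_j$ is bounded in $C^{1-\beta}$ uniformly in $j$ and $t$.

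The $\omega_j$ are equicontinuous in time with values in distributions. Testing the inequality
for $|\omega_j|$ with $1-\chi(|x|/R)$ shows that they are tight in $L^1$ on bounded time
intervals. The energy identity bounds $\iint P(|\xi|^2)|\mathcal F\omega_j|^2\dd\xi\dd t$,
where $\mathcal F$ is the Fourier transform, and $P(\lambda)\to\infty$ as
$\lambda\to\infty$. Hence a subsequence converges to some $\omega$, weakly for every $t$ and
in $L^1$ for $t=0$ and a.e.\ $t$. At the latter times $u_j\to u$ uniformly. Thus $\omega$ is a
weak solution.

Let $t_0$ be a time of $L^1$ convergence, and let $\Phi$ be a barrier with
$\pm\omega(t_0)\le\Phi(t_0)$. The value of $\Phi$ for large $|x|$ is nonnegative at $t_0$ and
nondecreasing in $t$. So $(\pm\omega_j-\Phi)_+$ is integrable, and
\[
\ddt\int(\pm\omega_j-\Phi)_+\le\int|u_j-u||\nabla\Phi|+\frac1j\int|\Delta\Phi| .
\]
Letting $j\to\infty$ gives $\pm\omega(t_1)\le\Phi(t_1)$. Thus $\omega$ is admissible. To
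extend a classical solution on $[0,T_0]$, we apply this construction to $\omega(T_0)$ and use
part (ii). \qed

\subsection{Proof of Theorem \ref{th3}}

Since \eqref{Dini} fails, $\mu$ has infinite mass and $P$ is unbounded. So it suffices to find
a common modulus of continuity for the solutions of \eqref{approx}. Let $H>0$ bound the
$C^{1-\beta}$ seminorms of the $u_j$. The kernel $J$ is radial, positive, continuous and
decreasing. Put
\[
\theta(r)=\min\Big\{\frac12,\ \frac{r^{2+\beta}J(r)}{10H}\Big\},\qquad
\Omega(r)=\exp\int_1^r\frac{\theta(s)}s\dd s .
\]
Then $\Omega(r)\ge\min(r,1)^{1/2}$ and $\Omega(2r)\le\sqrt2\,\Omega(r)$.

We claim that $\Omega(0+)=0$. If $\theta<\frac12$ near $0$, this is the failure of
\eqref{Dini}. Otherwise $\theta(r_i)=\frac12$ along a sequence $r_i\to0$. The monotonicity of
$J$ then gives $\theta\ge\frac1{16}$ on each interval $[r_i/2,r_i]$, and the claim follows
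again.

Choose $L>2\|\omega_0\|_{L^\infty}$ with $|\omega_0(x)-\omega_0(y)|\le\frac L2\Omega(|x-y|)$.
Suppose that some $\omega_j$ loses the modulus $L\Omega$. Since $\omega_j$ is smooth and tends
to zero at infinity, there is a first time at which
$\omega_j(x)-\omega_j(y)=L\Omega(r)$ for some pair with $r=|x-y|>0$. The time derivative of
this difference is then nonnegative.

On the other hand, the function
\[
\Upsilon(z)=L\Omega(r)-\big(\omega_j(x+z)-\omega_j(y+z)\big)
\]
is nonnegative and vanishes at $z=0$. Hence the Laplacian makes a nonpositive contribution to
the time derivative. The drift contributes at most
$Hr^{1-\beta}L\Omega'(r)\le\frac1{10}r^2J(r)L\Omega(r)$. The operator $\cL$ contributes
$-\int\Upsilon J$. In this integral we keep only $z=p-x$ and $z=p-y$, where $p$ runs over the
disc of radius $r/4$ about $(x+y)/2$. These points form two disjoint discs inside $|z|\le r$.
With $e=x-y$,
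\[
\Upsilon(p-x)+\Upsilon(p-y)=2L\Omega(r)-\big(\omega_j(p+e)-\omega_j(p-e)\big)
\ge(2-\sqrt2)L\Omega(r).
\]
Therefore $\int\Upsilon J\ge\frac\pi{16}(2-\sqrt2)r^2J(r)L\Omega(r)$. Since
$\frac\pi{16}(2-\sqrt2)>\frac1{10}$, the time derivative is negative, a contradiction. \qed

\subsection{Proof of Corollary \ref{cor}}

Here $J(z)=c_\gamma|z|^{-2-\gamma}$, with $c_\gamma$ bounded and $c_0=0$. If
$\gamma\ge2\alpha$, then $\theta$ has a positive lower bound on $(0,1]$, so $\Omega$ is a
H\"older modulus. This proves (ii).

Let $\gamma<2\alpha$. Choose a compact interval $\cA\subset(0,\frac12)$ with $\alpha$ in its
interior, and take $A=1$. For $(\alpha',\gamma')$ close to $(\alpha,\gamma)$, the left side of
\eqref{small} is at most $C\rho^{2\alpha'-\gamma'}$. So \eqref{small} holds for all these
exponents with one small $\rho$. Let
\[
\omega_0=e^{s\Delta}\Big(\big(1-\tfrac{\eps_*}2\big)\sgn(x_1)\mathbf 1_{|x|\le2\rho/\eps_*}\Big).
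\]
For small $s$, every function within $\eps_*/4$ of $\omega_0$ in $L^\infty$ satisfies
\eqref{data}. Part (i) now follows from Theorems \ref{th1} and \ref{th2}, with
$T_2=2T\max_{\alpha'\in\cA}\rho^{2\alpha'}$. \qed

\appendix

\section{Comparison principle for classical solutions}\label{app}

In this appendix we prove Theorem \ref{th2}(ii). By \eqref{Dini} we have $\nu<\infty$. Hence
the integral defining $\cL f$ converges absolutely wherever a bounded function $f$ is locally
Lipschitz.

Let $\omega$ be classical, let $\Phi$ be a barrier with $\pm\omega(t_0)\le\Phi(t_0)$, and put
$v=(\pm\omega-\Phi)_+$. As in the proof of part (iii), $\Phi\ge0$ for large $|x|$, so $v$ is
bounded in $L^1\cap L^\infty$. Off the line $x_2=0$ the equation holds almost everywhere. The
pointwise inequality $\cL f_+\le\mathbf 1_{f>0}\cL f$ therefore gives
\[
v_t+\operatorname{div}(uv)+\cL v\le0\qquad\text{for }x_2\ne0 .
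\]

We test this with $\chi(|x|/R)-g_j$, where $g_j=\chi(j|x_2|)\chi(|x|/R)$. Since $u$ is bounded
and $|u_2|\le C|x_2|^{1-\beta}$, we have $\|u\cdot\nabla g_j\|_{L^1}\to0$ as $j\to\infty$.
Moreover, $\|g_j(\cdot+z)-g_j\|_{L^1}\le C_R\min(|z|,1/j)$. So $\|\cL g_j\|_{L^1}\to0$ by
dominated convergence. Since $v(t_0)=0$, we are left with
\[
\int v(t_1)\chi(|x|/R)\dd x\le C\Big(\frac1R+\int\min(|z|/R,1)J(z)\dd z\Big)
\int_{t_0}^{t_1}\|v\|_{L^1}\dd t .
\]
The right side tends to zero as $R\to\infty$. Hence $v(t_1)=0$. \qed

\end{document}
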